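\documentclass[aps,prb,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\T}{\mathcal{T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title{Anderson localization and metric disorder: the localization length of light is infinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The propagation of light through a random, time independent metric is studied. Flores and Bologna conjectured a power law between the localization length and the size of the space fluctuations, with a fitted exponent $0.955$. We prove that in three dimensions this length is infinite, at every frequency and for every bounded, statistically homogeneous disorder. The time averaged third moment of a wave packet grows at least linearly in time, with a coefficient independent of the disorder, and the second moment grows at least logarithmically. If permittivity and permeability differ by an amount $\eta$, the ratio of wavelength to localization length is at most of order $\eta^{1/3}$. Static metric fluctuations, at the Planck scale or any other, therefore cannot localize the background radiation.
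\end{abstract}

\maketitle

\section{Introduction}

Anderson localization \cite{anderson} is the arrest of wave transport by interference in a random medium. First found for electrons, it also occurs for classical waves. For electromagnetic waves in three dimensions it has been proved near the gap edges of randomly perturbed photonic crystals \cite{fk}, and it has been simulated \cite{yamilov} and observed \cite{goi} in metallic aggregates. Since a fluctuating metric acts on light as a random medium \cite{hu}, one may ask whether space itself can localize radiation. Flores and Bologna \cite{fb08} conjectured that the localization length $L_c$, the reduced wavelength $\lambda^*=c/\omega$ and the size $\Delta R$ of the fluctuations obey, in $D$ dimensions,
\begin{equation}
\lambda^*/L_c=g_D(\Delta R/\lambda^*),\qquad g_D(x)\sim x^{\nu}\quad (x\ll1).
\label{conj}
\end{equation}
Inserting the background radiation, the Planck length and the size of the universe, they obtained $\nu=0.955$, near the value $\nu=1$ of their earlier scalar model \cite{fb05}.

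Two later developments bear on (\ref{conj}). For scalar waves of low frequency in a medium with a finite range of dependence, Duerinckx and Gloria \cite{dg} proved a lower bound on the width of eigenstates. It corresponds to $\nu\ge3/2$ in $D=3$ if $\Delta R$ is that range, and it leaves open whether $L_c$ is finite. For light, Micklitz and Altland \cite{ma} argued from an effective field theory that helicity conservation gives a topological protection against localization, over a distance set by helicity relaxation. Theirs is the work closest to this one, and the physical idea of this protection belongs to them. To our knowledge it has not been proved, and no bound on the spreading or on the protected distance has been established for arbitrary disorder. We supply the proof and both bounds.

The method also has antecedents. Photon helicity carries Chern number $\pm2$ \cite{bsn}, and topology constrains the spectrum of Dirac operators whatever the background field \cite{vw}. Invariants written with a trace per unit volume \cite{bes} exclude exponential localization at the boundary of lattice topological insulators \cite{psb,stoiber}. We use the odd invariant of Ref.~\cite{psb}. In two dimensional Hall systems, topology is known to force the growth of moments of order above $24$, near some energy \cite{gks,prr}. Here we reach the second and third moments, at every frequency. A recent preprint \cite{oai} obtains absolutely continuous spectrum for the lattice Anderson model at weak disorder. Our statement concerns dynamics instead of spectral type, and it needs no weak disorder.

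We assume only that the medium is lossless, nondispersive, bounded, time independent and homogeneous on average. No smoothness, independence or decay of correlations is required. We derive the bounds on the localization length in section II and apply them to Planck-scale fluctuations in section III.

\section{Localization length for electromagnetic waves}

Set $c=1$ and $F=(\mathbf E+i\mathbf H,\mathbf E-i\mathbf H)$. For tensors $\epsilon(x)$ and $\mu(x)$, Maxwell's equations read
\begin{equation}
i\,a\,\partial_tF=\Gamma F,\qquad \Gamma=\Sigma\curl,\qquad
\Sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
a=\frac12\begin{pmatrix}\epsilon+\mu&\epsilon-\mu\\ \epsilon-\mu&\epsilon+\mu\end{pmatrix}.
\label{maxwell}
\end{equation}
More generally, let $a(x)$ be any measurable random Hermitian $6\times6$ matrix with
\begin{equation}
a_-\le a(x)\le a_+,\qquad 0<a_-\le1\le a_+<\infty .
\label{bounds}
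\end{equation}
Its probability law is assumed invariant under a lattice $\ell\mathbb Z^3$ of translations, with unit cell $\Lambda$. This includes invariance under all translations. The block diagonal part $a^0$, which also obeys (\ref{bounds}), and the mismatch $\eta$ are
\begin{equation}
a^0=\tfrac12(a+\Sigma a\Sigma),\qquad \eta=\operatorname{ess\,sup}\|a(x)-a^0(x)\| ,
\end{equation}
where the supremum is over positions and realizations. In (\ref{maxwell}), $\eta=\frac12\sup\|\epsilon-\mu\|$. Helicity is conserved when $\eta=0$ \cite{fc}.

The field $\psi=a^{1/2}F$ evolves with the self-adjoint operator $M=a^{-1/2}\Gamma a^{-1/2}$ on $L^2(\mathbb R^3;\mathbb C^6)$, and $|\psi|^2$ is proportional to the energy density. We write $G(z)=(M-z)^{-1}$. Fix a closed band $I\subset(0,\infty)$ of width $|I|>0$. Fix also a smooth filter $0\le f\le1$, compactly supported in $(0,\infty)$ and equal to one in a neighborhood of $I$. Filtered fields lie in the range of $M$, so they satisfy the Gauss laws.

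For an operator $A$ with kernel $A(x,y)$ define
\begin{equation}
m_p[A]=\ell^{-3}\,\mathbb E\int_\Lambda dy\int dx\,|x-y|^p\,\tr|A(x,y)|^2 ,
\end{equation}
where $\mathbb E$ is the disorder average. The time averaged moments of the energy emitted by point sources, and the corresponding localization lengths, are
\begin{equation}
\bar m_p(T)=\int_0^\infty\frac{dt}{T}\,e^{-t/T}\,m_p[f(M)e^{-itM}],\qquad
L_c^{(p)}=\sup_T\left(\frac{\bar m_p(T)}{\bar m_0}\right)^{1/p}.
\label{Lc}
\end{equation}
The total weight $\bar m_0$ does not depend on $T$. If the averaged intensity decays exponentially with distance, uniformly in time, all these lengths are finite. We put $L_c=L_c^{(3)}$.

\medskip
\noindent\textbf{Theorem.} \emph{There are constants $T_0$ and $C_0$, depending only on $a_\pm$, $f$ and $I$, such that for $T_0\le T\le 1/(C_0\eta)$}
\begin{align}
m_3\big[f(M)\,G(\omega+i/2T)\big]&\ge T^2/2\qquad\text{for every }\omega\in I,\label{green}\\
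\bar m_3(T)&\ge \frac{|I|\,T}{4\pi},\label{third}\\
\bar m_2(T)&\ge \frac{a_-|I|}{120}\,\ln(|I|T).\label{second}
\end{align}
\emph{For $\eta=0$ these bounds hold for all $T\ge T_0$.}
\medskip

The derivation has six steps. It shows that a unitary function of $M$ carries a winding number which the disorder cannot change, and that this forces its kernel to have a long range. Below, $C$ denotes constants that depend only on $a_\pm$, $f$, $I$ and the order of the derivatives involved. We put $\delta=1/2T$ and assume $\delta\le|I|$.

\medskip
\noindent\emph{1. Trace per unit volume.}
The essentially bounded, measurable random operators that are covariant under $\ell\mathbb Z^3$ form a von Neumann algebra. It contains $a$ and the bounded functions of $M$ and $\Gamma$. With $\chi$ the indicator of $\Lambda$,
\[
\T(A)=\ell^{-3}\,\mathbb E\operatorname{Tr}(\chi A\chi)
\]
is a faithful, normal, semifinite trace on this algebra \cite{lpv}. For a translation invariant operator with symbol $\hat A(p)$ it equals $(2\pi)^{-3}\int\tr\hat A(p)\,d^3p$.

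The norms $\|A\|_p=\T(|A|^p)^{1/p}$ obey the H\"older and Minkowski inequalities. Moreover $\|A\|_p^p=\int_0^\infty s_t(A)^p\,dt$, where the generalized singular values satisfy $s_t(A+B)\le\|A\|+s_t(B)$ \cite{fack}. Suppose that for each $\theta>0$ we have an operator $B^\theta$ with $\|B-B^\theta\|\le\theta$. Then
\begin{equation}
\|B\|_3^3=3\int_0^\infty\!d\theta\int_0^\infty\!dt\,\big(s_t(B)-\theta\big)_+^2\le3\int_0^\infty\|B^\theta\|_2^2\,d\theta .
\label{split}
\end{equation}
This is the usual splitting of real interpolation.

Put $A(k)=e^{-ik\cdot x}Ae^{ik\cdot x}$, and let $\partial_jA$ be its derivative in $k_j$ at $k=0$. The derivation $\partial_j$ multiplies kernels by $-i(x_j-y_j)$ and acts on symbols as $\partial/\partial p_j$. Hence
\[
m_2[A]=\sum_j\|\partial_jA\|_2^2,\qquad m_4[A]=\sum_{j,l}\|\partial_j\partial_lA\|_2^2,\qquad m_3^2\le m_2m_4 .
\]
Since $\T(A(k))=\T(A)$, we have $\T(\partial_jA)=0$ whenever the derivative exists in $\|\cdot\|_1$. This allows integration by parts.

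Let $S_j=\Sigma\,(i\hat x_j\times)$, a constant Hermitian matrix of norm one. Then $\Gamma(k)=\Gamma+k\cdot S$, and
\begin{equation}
M(k)=M+k\cdot V,\qquad V_j=a^{-1/2}S_ja^{-1/2},\qquad\|V_j\|\le v\equiv1/a_-,\qquad\partial_jG=-GV_jG .
\label{vel}
\end{equation}

\medskip
\noindent\emph{2. Number of modes.}
The spectral projection $P$ of $M$ on $(0,\omega]$ satisfies
\begin{equation}
\T(P)\le(a_+\omega)^3/3\pi^2 .
\label{dos}
\end{equation}
To see this, take $K>a_+\omega$ and let $\Pi$ be the spectral projection of $\Gamma$ on $(0,K]$, so that $\T(\Pi)=K^3/3\pi^2$. For $\psi=P\psi$ and $F=a^{-1/2}\psi$,
\[
\|\Gamma F\|^2\le a_+\|M\psi\|^2\le a_+\omega\langle\psi,M\psi\rangle=a_+\omega\langle F,\Gamma F\rangle .
\]
If $\Pi F=0$, then also $K\langle F,\Gamma F\rangle\le\|\Gamma F\|^2$, because $K\Omega\le\Omega^2$ for $\Omega\notin(0,K]$. This forces $\langle\psi,M\psi\rangle=0$, and so $\psi=0$.

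Thus $\Pi a^{-1/2}P$ is injective on the range of $P$. Its polar decomposition gives an element $U$ of the algebra with $U^*U=P$ and $UU^*\le\Pi$. Therefore $\T(P)\le\T(\Pi)$, and (\ref{dos}) follows as $K\downarrow a_+\omega$.

\medskip
\noindent\emph{3. Smooth functions of $M$.}
Join the medium to the vacuum by $a_s=1+s(a-1)$, $0\le s\le1$, which obeys (\ref{bounds}). Let $M_s$ be the corresponding operator, and let $h$ be smooth and supported in $\operatorname{supp}f$. Two facts are needed.

(i) The map $(s,k)\mapsto h(M_s)(k)$ is smooth in every norm $\|\cdot\|_p$, $1\le p\le\infty$. Each derivative is bounded by $C\|h\|_{C^n}$ for some $n$.

(ii) If two media obey (\ref{bounds}) and $\|a-a'\|\le\eta$, then $\|G(z)-G'(z)\|\le C\eta/|\mathrm{Im}\,z|^2$ for $z$ in a fixed bounded set, and $\|h(M)-h(M')\|\le C\eta\|h\|_{C^n}$.

Both follow from
\[
(M_s(k)-z)^{-1}=a_s^{1/2}\,(\Gamma+k\cdot S-za_s)^{-1}\,a_s^{1/2},\qquad
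\|(\Gamma+k\cdot S-za_s)^{-1}\|\le\frac1{a_-|\mathrm{Im}\,z|}.
\]
The square root is a smooth and Lipschitz function on matrices obeying (\ref{bounds}). So, for bounded $z$, the resolvent identity gives the first part of (ii). It also bounds the derivatives of order $n$ in $(s,k)$ by $C|\mathrm{Im}\,z|^{-n-1}$.

Now use the Helffer--Sj\"ostrand formula $h(M)=\pi^{-1}\int\bar\partial\tilde h(z)\,G(z)\,d^2z$. Here, for any given $n$, $\tilde h$ is a compactly supported extension of $h$ with $|\bar\partial\tilde h|\le C\|h\|_{C^{n+1}}|\mathrm{Im}\,z|^n$ \cite{davies}. This proves the rest of (ii), and (i) for $p=\infty$.

For $p=1$ write $h=h\,h_1^n$, where $h_1\in C_c^\infty(0,\infty)$ equals one on $\operatorname{supp}f$. By the Leibniz rule, every term in a derivative of order $n$ contains an undifferentiated factor. That factor is bounded in $\|\cdot\|_1$ by (\ref{dos}), and the others are bounded in operator norm. Taylor's formula then gives smoothness in $\|\cdot\|_1$. The remaining $p$ follow from $\|A\|_p^p\le\|A\|^{p-1}\|A\|_1$.

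\medskip
\noindent\emph{4. A winding number independent of the disorder.}
For $\omega\in I$ and $z=\omega+i\delta$ consider the function of the spectral variable $\Omega$
\[
w(\Omega)=1+\frac{2i\delta}{\Omega-z}=e^{i\beta(\Omega)},\qquad\beta(\Omega)=2\arctan\frac{\delta}{\Omega-\omega}.
\]
For $q=1$ or $2$ let $u=\exp(if^q\beta)$, with $u(\omega)=-1$. This function is smooth, has modulus one and equals $1$ outside $\operatorname{supp}f$. Its phase $\Theta$ changes by $-2\pi$ along the real line.

The difference $h_\delta=u-1-f^q(w-1)$ vanishes where $f$ is $0$ or $1$. Elsewhere $\beta$ and its derivatives are $O(\delta)$, and the terms linear in $\beta$ cancel. Consequently the unitary operator $W=u(M)$ has the form
\begin{equation}
W=1+2i\delta\,f(M)^q\,G(z)+h_\delta(M),\qquad\|h_\delta\|_{C^n}\le C\delta^2 .
\label{W}
\end{equation}
We claim that, for a suitable $C_0$ and $T\le1/(C_0\eta)$,
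\begin{equation}
\sum_j\|\partial_jW\|_3^3\ge\frac3\pi .
\label{key}
\end{equation}

Let $W_s$ and $W_s^0$ be built from $a_s$ and from its block diagonal part. By (ii) and (\ref{W}), $\|W_s-W^0_s\|\le C\eta/\delta$. Choose $C_0$ so that this is at most $1/5$. Since $W_s^0$ is unitary and block diagonal, the two diagonal $3\times3$ blocks $Z_s^\pm$ of $W_s$ are invertible, with $\|(Z_s^\pm)^{-1}\|\le5/4$. For either block define
\begin{equation}
Q=\varepsilon^{ijl}\,\T(c_ic_jc_l),\qquad c_j=Z^{-1}\partial_jZ ,
\end{equation}
where $\varepsilon^{ijl}$ is the antisymmetric symbol and repeated indices are summed.

By (i) we may differentiate $Q$ in $s$. With $\zeta=Z^{-1}dZ/ds$ we have $dc_i/ds=\partial_i\zeta+[c_i,\zeta]$, so
\[
\frac{dQ}{ds}=3\varepsilon^{ijl}\,\T\big((\partial_i\zeta+[c_i,\zeta])\,c_jc_l\big).
\]
The commutator contributes $3\varepsilon^{ijl}\T(\zeta(c_jc_lc_i-c_ic_jc_l))=0$. The other term vanishes after integration by parts, because $\varepsilon^{ijl}c_jc_l=-\varepsilon^{ijl}\partial_j(Z^{-1})\,\partial_lZ$ has zero divergence. Thus $Q$ keeps its vacuum value.

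In vacuum $Z^+$ has the symbol $1+(u(|p|)-1)P_+$. Here $P_+$ projects on the circular polarization $e=(\hat\vartheta+i\hat\phi)/\sqrt2$, with $(\vartheta,\phi)$ the polar angles of $p$. In terms of differential forms in $p$,
\[
Z^{-1}dZ=i\,d\Theta\,P_++(1-\bar u)\,P_+dP_++(u-1)(1-P_+)\,dP_+ .
\]
Only the terms with exactly one radial differential survive in the cube, so
\[
\tr(Z^{-1}dZ)^3=3i\,(2\cos\Theta-2)\,d\Theta\wedge\tr(P_+\,dP_+\wedge dP_+).
\]
From $e^\dagger de=-i\cos\vartheta\,d\phi$ we get $\tr(P_+dP_+\wedge dP_+)=i\sin\vartheta\,d\vartheta\wedge d\phi$, whose integral is $4\pi i$. The radial integral of $(2\cos\Theta-2)\,d\Theta$ is $4\pi$. For $Z^-$ the vector $e$ is conjugated and the sign is reversed. Hence, for every admissible medium,
\begin{equation}
|Q|=\frac{48\pi^2}{(2\pi)^3}=\frac6\pi .
\label{sumrule}
\end{equation}

H\"older's inequality and the inequality of the means give
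\[
|Q|\le6\,(5/4)^3\prod_j\|\partial_jZ\|_3\le2\,(5/4)^3\sum_j\|\partial_jZ\|_3^3 .
\]
Finally $\partial_jZ^+\oplus\partial_jZ^-=\frac12(\partial_jW+\Sigma\,\partial_jW\,\Sigma)$ at $s=1$, so that $\|\partial_jZ^+\|_3^3+\|\partial_jZ^-\|_3^3\le\|\partial_jW\|_3^3$. Adding the two blocks and using $2(4/5)^3>1$ proves (\ref{key}).

\medskip
\noindent\emph{5. Third moment.}
Take $q=1$. We smooth $W$ with a Gaussian, as in Ledoux's proof of improved Sobolev inequalities \cite{ledoux}:
\[
W_\theta=\int\gamma_\theta(k)\,W(k)\,d^3k,\qquad\gamma_\theta(k)=(\theta/2)^3e^{-\pi\theta^2k^2/4}.
\]
Since $W$ is unitary, $\|\partial_jW_\theta\|\le\int|\partial\gamma_\theta/\partial k_j|\,d^3k=\theta$. The smoothing multiplies the kernel of $W-1$ by $e^{-r^2/\pi\theta^2}$, where $r=|x-y|$.

Apply (\ref{split}) to $B=\partial_jW$ with $B^\theta=\partial_j(W-W_\theta)$, and sum over $j$. Using
\[
\int_0^\infty\big(1-e^{-r^2/\pi\theta^2}\big)^2d\theta=(2-\sqrt2)\,r
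\]
we find $\sum_j\|\partial_jW\|_3^3\le3(2-\sqrt2)\,m_3[W-1]$. With (\ref{key}) this gives
\begin{equation}
m_3[W-1]\ge\frac{1}{(2-\sqrt2)\pi}>0.54 .
\end{equation}
Now $m_3^{1/2}$ is a seminorm, and $m_3[h_\delta(M)]\le C\delta^4$ by (i). So (\ref{W}) gives $4\delta^2m_3[f(M)G(z)]\ge1/2$ once $T_0$ is large enough. This is (\ref{green}).

Next, $G(z)=i\int_0^\infty e^{izt}e^{-itM}dt$. Plancherel's theorem yields
\[
2\pi T\,\bar m_3(T)=\int_{\mathbb R}m_3[f(M)G(\omega+i\delta)]\,d\omega\ge|I|\,T^2/2 ,
\]
which is (\ref{third}).

\medskip
\noindent\emph{6. Second moment.}
Take $q=2$, and abbreviate $f=f(M)$, $w=w(M)$ and $\tilde V_j=fV_jf$. From (\ref{vel}) and (\ref{W}), $\partial_jW=B_j+Y_j$ with
\[
B_j=-2i\delta\,G\tilde V_jG,\qquad Y_j=(\partial_jf)(w-1)f+f(w-1)\,\partial_jf+\partial_jh_\delta(M).
\]
For every $\Omega$ we have $\int|w(\Omega)-1|^3d\omega=16\delta$. With (\ref{dos}) and (i), this gives $\int_I\|Y_j\|_3^3\,d\omega\le C\delta$. Then (\ref{key}) and Minkowski's inequality imply
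\begin{equation}
\sum_j\int_I\|B_j\|_3^3\,d\omega\ge\frac{3|I|}{\pi}-C\delta^{1/3}.
\label{lower}
\end{equation}

Left and right multiplication by $M$ commute on the Hilbert space with norm $\|\cdot\|_2$. Let $\sigma(d\Omega,d\Omega')$ be their joint spectral measure in the vector $\tilde V_j$, summed over $j$. This is a finite measure, independent of $\omega$ and $\delta$. Put $\xi=\Omega-\Omega'$.

We have $\|B_j\|\le2v/\delta$. Also $[M,B_j]=[w,\tilde V_j]$, which has norm at most $2v$. The time average
\[
\bar B_j(\tau)=\int_0^\infty\frac{dt}{\tau}\,e^{-t/\tau}\,e^{itM}B_j\,e^{-itM}
\]
therefore satisfies $\|B_j-\bar B_j(\tau)\|\le2v\tau$. Apply (\ref{split}) with $B^\theta=\bar B_j(\theta/2v)$ for $\theta\le2v/\delta$, and with $B^\theta=0$ for larger $\theta$. The result is
\[
\sum_j\|B_j\|_3^3\le6v\int_0^{1/\delta}\!d\tau\int\frac{4\delta^2\,d\sigma}{|\Omega-z|^2\,|\Omega'-z|^2\,(1+\xi^2\tau^2)} .
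\]
The integrals over $\omega$ and $\tau$ are elementary:
\[
\int_{\mathbb R}\frac{d\omega}{|\Omega-z|^2|\Omega'-z|^2}=\frac{2\pi}{\delta(\xi^2+4\delta^2)},\qquad
\int_0^{1/\delta}\!\frac{d\tau}{1+\xi^2\tau^2}\le\min\Big(\frac1\delta,\frac{\pi}{2|\xi|}\Big)\le\frac{3}{\sqrt{\xi^2+4\delta^2}} .
\]
Comparing with (\ref{lower}),
\begin{equation}
144\pi v\int\frac{\delta\,d\sigma}{(\xi^2+4\delta^2)^{3/2}}\ge\frac{3|I|}{\pi}-C\delta^{1/3}.
\label{scale}
\end{equation}

For fixed $T\le1/(C_0\eta)$, this argument applies to every $\delta$ between $1/2T$ and $|I|$. Integrate (\ref{scale}) over that range with the weight $d\delta/\delta$. Since $\int_{1/2T}^\infty(\xi^2+4\delta^2)^{-3/2}d\delta\le\frac12(\xi^2+T^{-2})^{-1}$, we obtain
\begin{equation}
2\int\frac{d\sigma}{\xi^2+T^{-2}}\ge\frac{|I|}{12\pi^2v}\ln(|I|T)-C .
\label{log}
\end{equation}

Duhamel's formula and (\ref{vel}) give
\[
d(t)\equiv\sum_j\|f\,(\partial_je^{-itM})\,f\|_2^2=\int\frac{2-2\cos\xi t}{\xi^2}\,d\sigma .
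\]
The average $\bar d(T)$ of $d(t)$ with the weight $e^{-t/T}/T$ is exactly the left side of (\ref{log}). On the other hand, $(\partial_je^{-itM})f=\partial_j(e^{-itM}f)-e^{-itM}\partial_jf$. Hence $\bar d(T)^{1/2}\le\bar m_2(T)^{1/2}+C$. As $12\pi^2<120$, the bound (\ref{second}) follows for $T_0$ large enough. This completes the proof. $\square$

\medskip
The relation that replaces (\ref{conj}) now follows by scaling. Take a band and a filter of fixed shape around a frequency $\omega$, and measure lengths in units of $\lambda^*$. This leaves $a_\pm$ and $\eta$ unchanged, and no constant above depends on $\ell$. In these units $\bar m_0\le C$ by (\ref{dos}). Choosing $T=1/(C_0\eta)$ in (\ref{third}) and (\ref{second}), or $T\to\infty$ if $\eta=0$, gives for all sufficiently small $\eta$
\begin{equation}
\frac{\lambda^*}{L_c}\le C\,\eta^{1/3},\qquad\frac{\lambda^*}{L_c^{(2)}}\le\frac{C}{\sqrt{\ln(1/\eta)}} .
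\label{law}
\end{equation}
The constant, and the range of $\eta$, depend only on $a_\pm$ and on the shape of the band and filter. They depend neither on $\omega$ nor on the correlation length of the disorder.

\section{Planck-scale fluctuations as a metric disorder source}

Consider light in the static geometry $ds^2=g_{00}(x)\,dt^2+\gamma_{ij}(x)\,dx^idx^j$. The vacuum Maxwell equations take the form (\ref{maxwell}) with \cite{plebanski}
\begin{equation}
\epsilon^{ij}=\mu^{ij}=\sqrt{\frac{\det\gamma}{-g_{00}}}\;\gamma^{ij}.
\label{pleb}
\end{equation}
Let the metric be random, homogeneous on average and uniformly nondegenerate, so that (\ref{bounds}) holds. Its fluctuations may be of order one, and $\Delta R$ may be their correlation length, their displacement amplitude or any other scale. In every case (\ref{pleb}) gives $\eta=0$. By (\ref{law}), the function in (\ref{conj}) is
\begin{equation}
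g_3(x)=0\qquad\text{for all }x ,
\label{g3}
\end{equation}
whether the localization length is defined by the third moment or by the mean square displacement. Time independent components $g_{0i}$ only modify the diagonal blocks of $a$, so they do not change this result while (\ref{bounds}) holds.

For the background radiation ($\lambda\sim10^{-3}$ m) and $\Delta R\sim10^{-35}$ m, the value $\nu=0.955$ rests on taking $L_c\sim10^{26}$ m, that is $\lambda^*/L_c\sim10^{-30}$. By (\ref{g3}) this ratio is exactly zero, and no finite exponent describes it. The value $\nu=1$ of Ref.~\cite{fb05} was obtained from a scalar equation. That reduction discards the polarization projector $P_+$, on which the invariant (\ref{sumrule}) rests. Nor is there a conflict with one dimensional localization: a layered metric may confine light across the layers while it spreads along them.

The conclusion also holds frequency by frequency. Let $\rho(\omega)$ be the density of modes per unit volume, which exists and is finite for almost every $\omega$ by (\ref{dos}). At almost every $\omega\in I$, Fatou's theorem gives $T^{-1}m_0[f(M)G(\omega+i/2T)]\to2\pi\rho(\omega)$. Define the radius $R$ of the field of a source of frequency $\omega$ and coherence time $T$ by $R^3=m_3/m_0$ for this operator. Then (\ref{green}) gives
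\begin{equation}
\liminf_{T\to\infty}\frac{R^3}{T}\ge\frac{1}{4\pi\rho(\omega)} .
\label{radius}
\end{equation}
If $\rho$ is close to its vacuum value $\omega^2/\pi^2c^3$, this reads $R^3\gtrsim(\pi/4)\,\lambda^{*2}cT$. The exponent $1/3$ is the one that Guarneri's bound \cite{guarneri} gives in three dimensions when the spectrum is absolutely continuous. Here nothing is assumed about the spectral type.

Cosmic expansion can be included exactly. Equation (\ref{pleb}) is unchanged when the metric is multiplied by any positive function of space and time. The theorem therefore applies, in conformal time and comoving distance, to every geometry conformal to one of those above.

A finite localization length thus requires a cause other than a static metric, such as matter with $\epsilon\ne\mu$. If Planck-scale physics produced a mismatch $\eta\sim(\Delta R/\lambda^*)^\alpha$, then (\ref{law}) would require $\nu\ge\alpha/3$. This constraint is rigorous, but it is too weak to estimate the effect of the actual matter in the universe.

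\section{Conclusions}

In a bounded, time independent and statistically homogeneous random metric in three dimensions, the localization length of light is infinite at every frequency. The conjectured relation (\ref{conj}) is replaced by the exact result (\ref{g3}). The spreading obeys the bounds (\ref{green})--(\ref{second}), which hold for any strength of the disorder and follow from the invariant (\ref{sumrule}). When permittivity and permeability differ slightly, the localization length is at least of order $\lambda^*\eta^{-1/3}$. In particular, static Planck-scale fluctuations of the metric do not localize the background radiation, at the size of the universe or at any other distance.

These results concern moments averaged over the disorder and the source position. They do not determine the spectral type or the mean free path, and the exponents are not claimed to be optimal. Scalar waves and general time dependent fluctuations are outside their scope.

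\end{document}
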